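\documentclass{article}

\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{la}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{Remark}[thm]{Remark}
\newenvironment{rem}{\begin{Remark}\rm}{\end{Remark}}
\newtheorem{Number}[thm]{\!\!}
\newenvironment{numba}{\begin{Number}\rm}{\end{Number}}

\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\bH}{{\mathbb H}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\ve}{\varepsilon}
\newcommand{\mto}{\mapsto}
\newcommand{\sub}{\subseteq}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\BV}{BV}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Or}{O}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Imag}{Im}

\begin{document}
\begin{center}
{\bf\Large Lipschitz groups of $L^2$-functions and\\[2.3mm]
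Hilbert's fifth problem for Hilbert manifolds}\vspace{4mm}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
We construct a group law on the Hilbert space $\ell^2$ whose
multiplication and inversion are globally Lipschitz, and which has
arbitrarily small subgroups isomorphic to $\SU(2)$.
Thus Hilbert's fifth problem has a negative answer for Lipschitz groups
modeled on Hilbert spaces. The group law comes from a bi-Lipschitz
homeomorphism between $\ell^2$ and $L^2([0,1],\SU(2))\times\ell^2$.
By contrast, we show that every abelian Lipschitz group modeled on a
Hilbert space is a Lie group, and that this fails for general Banach spaces.
\end{abstract}

\tableofcontents

\section{Introduction and statement of main results}
Banach--Lie theory needs very little regularity of the curves it works with.
Gl\"{o}ckner, Schmeding, and Suri~\cite{GSS} showed that the continuous
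$\BV$-functions with values in a Banach--Lie group~$K$ form a
Banach--Lie group $\BV([0,1],K)$, and that suitable vector measures
have evolutions in this group.
A more basic question is how much regularity the theory needs of the
\emph{group law}. This is Hilbert's fifth problem.
In finite dimensions, continuity suffices \cite{Gle,MaZ}.
We decide whether Lipschitz continuity suffices in infinite dimensions.

Let us call a topological group~$G$ a \emph{Lipschitz group modeled on}
a Banach space~$E$ if there is a homeomorphism~$\phi$ from an open
identity neighborhood onto an open subset of~$E$, with $\phi(e)=0$, such that
\[
(x,y)\mto \phi\big(\phi^{-1}(x)\,\phi^{-1}(y)^{-1}\big)
\]
is Lipschitz near $(0,0)$. Every Banach--Lie group is of this kind.\\[2.3mm]
{\bf Hilbert's fifth problem in infinite dimensions.}
Mere continuity is too weak a hypothesis: by Bessaga and
Pe{\l}czy\'{n}ski~\cite{BaP}, many groups of measurable functions
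are homeomorphic to~$\ell^2$.
On the other hand, Birkhoff~\cite{Bir} obtained an analytic structure
if the translations differ from the identity, in a chart, by maps whose
Lipschitz constants tend to~$0$ near~$e$.
Enflo~\cite{Enf} studied the range in between, and proved results on square
roots and on linearization for groups with uniformly continuous operations.
These use further hypotheses, such as uniform versions of the absence of small
subgroups and geometric conditions on~$E$.
See \cite[Chapter~17]{BaL} for an account of the problem, \cite{Ros} for a
metric approach, and \cite{Dou} for work on non-commutative group laws on a
specially constructed Banach space.

Our main result shows that Lipschitz continuity does not exclude small
subgroups, even for a global chart and the best possible modeling space.
We know of no earlier Lipschitz group which is not a Banach--Lie group.

\begin{thm}\label{main}
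There is a group law on $\ell^2$ with the following properties.
\begin{itemize}
\item[\rm(a)]
The multiplication $\ell^2\times\ell^2\to\ell^2$ and the inversion
$\ell^2\to\ell^2$ are Lipschitz.
\item[\rm(b)]
Each identity neighborhood contains a subgroup isomorphic to $\SU(2)$.
\end{itemize}
In particular, this Lipschitz group admits no injective continuous
homomorphism to a Banach--Lie group.
\end{thm}

\noindent
{\bf Groups of square-integrable functions.}
Identify $\SU(2)$ with the group of unit quaternions.
The completion of $\BV([0,1],\SU(2))$ in the mean square metric is the
group $L^2([0,1],\SU(2))$ of all classes of measurable functions.
Its operations are Lipschitz and it has small subgroups.
The difficulty is to find a chart. We prove:

\begin{thm}\label{factor}
$L^2([0,1],\SU(2))\times\ell^2$ is bi-Lipschitz homeomorphic to $\ell^2$.
\end{thm}

\noindent
The existence of a homeomorphism is classical (cf.\ \cite{BaP} and
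Toru\'{n}czyk's factor theorem~\cite{Tor}), but those methods give no
Lipschitz bounds. Our proof has two ingredients:
\begin{itemize}
\item
a free Lipschitz action of $\SU(2)$ on a Hilbert space whose orbits have
uniformly bounded diameter (Proposition~\ref{action});
\item
a choice of a unit vector in each fibre of a measurable field of
$4$-dimensional subspaces of~$\ell^2$, which is Lipschitz for the
$L^2$-metrics (Proposition~\ref{selection}).
\end{itemize}
No continuous choice can be made fibre by fibre. We follow a martingale
approximation of the field instead, and perturb each step by Gaussian noise.
Avoiding a singularity by a random translation is an idea familiar from the
projection method of Hardt and Lin~\cite{HaL}.
Here it must be iterated indefinitely without loss in the constant.
This is possible because $|w|^{-2}$ is superharmonic on~$\R^4$.\\[2.3mm]
{\bf Abelian Lipschitz groups.}
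The group in Theorem~\ref{main} has to be non-abelian.

\begin{thm}\label{abelian}
Every abelian Lipschitz group modeled on a Hilbert space is isomorphic,
as a topological group, to a Lie group modeled on a Hilbert space.
\end{thm}

\noindent
The point is that no hypothesis on small subgroups is made.
Once these are excluded, we extract roots by a variant of
Enflo's argument~\cite{Enf}. The geometry of the modeling space
is needed as well.

\begin{thm}\label{banach}
Some separable Banach space carries an abelian group law with globally
Lipschitz operations which has no small subgroups and is not
isomorphic, as a topological group, to a Banach--Lie group.
\end{thm}

\noindent
{\bf Structure of the article.}
After preliminaries (Section~\ref{secprel}), we construct the action
(Section~\ref{secact}) and the choice of unit vectors (Section~\ref{secsel}).
They are combined in Section~\ref{secmain} to prove
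Theorems~\ref{main} and~\ref{factor}.
Section~\ref{secab}, which is independent of
Sections~\ref{secact}--\ref{secmain}, treats abelian groups.

\section{Preliminaries and notation}\label{secprel}

\begin{numba}
Hilbert spaces are real unless stated otherwise. For a Hilbert space~$V$,
we write $S(V)$ for its unit sphere and $\Or(V)$ for its orthogonal group,
metrized by the operator norm. For metric spaces, $M\approx M'$ means
that there is a bi-Lipschitz bijection $M\to M'$.
We let $K\cong\SU(2)$ be the unit sphere of the quaternions~$\bH$.
\end{numba}

\begin{numba}\label{omega}
Let $\Omega:=(\R^\N)^\N$, with the product of standard Gaussian measures.
Its coordinates are denoted $\xi_1,\xi_2,\ldots\in\R^\N$.
We let $\cF_k$ be the $\sigma$-algebra generated by $\xi_1,\ldots,\xi_k$
(thus $\cF_0$ is trivial), and $\E_k$ the conditional expectation
given~$\cF_k$. As a probability space, $\Omega$ is isomorphic to $[0,1]$
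modulo null sets. If $M$ is a closed subset of a separable Hilbert space~$V$,
then $L^2(\Omega,M)\sub L^2(\Omega,V)$ is the set of $M$-valued elements,
with the induced metric.
\end{numba}

\noindent
The next lemma is Pe{\l}czy\'{n}ski's decomposition method~\cite{Pel}.

\begin{la}\label{swindle}
Let $E$ be a Banach space and $M$, $Y$ be metric spaces with
$E\approx M\times Y$. Then $\ell^2(E)\approx M\times\ell^2(E)$.
\end{la}
\begin{proof}
Use the components of the image of $0\in E$ as base points.
Let $\ell^2(M)$ be the space of sequences whose distances from the base point
are square summable, with the $\ell^2$-metric; likewise for~$Y$. Then
\[
\ell^2(E)\approx\ell^2(M)\times\ell^2(Y)
\approx M\times\ell^2(M)\times\ell^2(Y)\approx M\times\ell^2(E).\qedhere
\]
\end{proof}

\section{A free action with uniformly bounded orbits}\label{secact}
Let $V:=\ell^2(\N,\bH)$, on which $K$ acts by left multiplication.
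We begin with an explicit form of the Eilenberg swindle
(cf.\ also~\cite{Kui}).

\begin{la}\label{frame}
For each $y_0\in S(V)$, there is a Lipschitz map $h\colon S(V)\to\Or(V)$
such that $h(y_0)=\id$ and $h(qy)=q\circ h(y)$ for all $q\in K$, $y\in S(V)$.
\end{la}
\begin{proof}
Let $A$ and $B$ be Hilbert spaces with orthogonal $K$-actions.
By a \emph{family} from $A$ to~$B$, we mean linear isometries
$T_y\colon A\to B$ for $y\in S(V)$ which are Lipschitz in~$y$
for the operator norm and satisfy $T_{qy}=qT_yq^{-1}$.
Write $A\sim B$ if there is a family of surjective isometries.
This is an equivalence relation.
For any family, the maps
\[
(a,b_1,b_2,\ldots)\mto
\big(T_ya+(1-p_y)b_1,\;p_yb_1+(1-p_y)b_2,\;p_yb_2+(1-p_y)b_3,\ldots\big)
\]
with $p_y:=T_yT_y^*$ show that $A\oplus\ell^2(B)\sim\ell^2(B)$.

Let $V_0$ be $V$ with the trivial action, and identify $\N\times\N$ with~$\N$.
The maps
\[
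(a_j)_j\mto(y_ia_j)_{i,j}\quad\mbox{and}\quad
(a_j)_j\mto(\overline{y_i}\,a_j)_{i,j}
\]
are real linear in $y\in V$ and multiply norms by $\|y\|$.
They define families from $V_0$ to~$V$ and from $V$ to~$V_0$, respectively.
Since $\ell^2(V)\cong V$ and $\ell^2(V_0)\cong V_0$ as representations,
we get $V\sim V_0\oplus V\sim V_0$.
Thus there is a Lipschitz family of surjective isometries
$T_y\colon V_0\to V$ with $T_{qy}=qT_y$. Set $h(y):=T_yT_{y_0}^{-1}$.
\end{proof}

\begin{numba}
Let $W:=L^2([0,\infty[,V)$. Fix a constant function
$x_0\colon[0,\infty[\,\to S(V)$ and let
\[
Z:=x_0+W,
\]
an affine space isometric to~$W$. For $x\in Z$, put
\[
m_x(t):=\Big(\int_0^t\|x(s)\|^2\,{\rm d}s\Big)^{1/2}.
\]
This function is continuous and non-decreasing, with $m_x(0)=0$ and
$m_x(t)\geq\sqrt{t}-\|x-x_0\|\to\infty$. Moreover,
\begin{equation}\label{mlip}
|m_x(t)-m_{x'}(t)|\leq\|x-x'\|\quad\mbox{for all $x,x'\in Z$ and $t\geq0$.}
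\end{equation}
We shall let $K$ multiply $x$ where $m_x\leq1$, and leave $x$ unchanged
where $m_x\geq2$.
\end{numba}

\begin{prop}\label{action}
There are an action $K\times Z\to Z$, $(q,x)\mto q.x$ which is a Lipschitz map,
and a Lipschitz map $y\colon Z\to S(W)$ such that $y(q.x)=q\,y(x)$.
\end{prop}
\begin{proof}
Let $\chi(m):=\sqrt{6}\max\{1-m,0\}$ and
$y(x)(t):=\chi(m_x(t))\,x(t)$. The substitution $r=m_x(t)^2$ gives
$\|y(x)\|^2=\int_0^16(1-\sqrt{r})^2\,{\rm d}r=1$.

Given $x,x'\in Z$, the set where $\min\{m_x,m_{x'}\}\leq2$ is a compact
interval $[0,T]$. After interchanging $x$ and~$x'$ if necessary, we have
\begin{equation}\label{head}
m_{x'}(T)\leq2,\quad\mbox{and}\quad m_x(t),m_{x'}(t)>2\;\mbox{ for $t>T$.}
\end{equation}
By (\ref{mlip}), $\|y(x)(t)-y(x')(t)\|$ is at most
\[
\sqrt6\,\|x(t)-x'(t)\|+\sqrt6\,\|x-x'\|\,\|x'(t)\|\,1_{[0,T]}(t).
\]
Hence $y$ is Lipschitz.

As $\bH\oplus W\cong V$, Lemma~\ref{frame} provides an equivariant
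Lipschitz map $h\colon S(\bH\oplus W)\to\Or(V)$ with $h(1,0)=\id$.
Let $\vartheta\colon[0,\infty[\,\to[0,\frac{\pi}{2}]$ be Lipschitz,
equal to $0$ on $[0,1]$ and to $\frac{\pi}{2}$ on $[2,\infty[$.
For $m\geq0$, $q\in K$, and $z\in S(W)$, set
\[
h_m(z):=h\big(\cos\vartheta(m),\,z\sin\vartheta(m)\big),\qquad
c(m,q,z):=h_m(qz)^{-1}\circ q\circ h_m(z).
\]
Then $c$ is a Lipschitz map to $\Or(V)$. We have $c(m,q,z)=q$ for $m\leq1$
and $c(m,q,z)=\id$ for $m\geq2$. Also, $c(m,1,z)=\id$ and
\begin{equation}\label{cocycle}
c(m,q',qz)\,c(m,q,z)=c(m,q'q,z).
\end{equation}
Define
\[
(q.x)(t):=c\big(m_x(t),q,y(x)\big)\,x(t).
\]
This changes $x$ only on a bounded interval and preserves $\|x(t)\|$.
Hence $q.x\in Z$ and $m_{q.x}=m_x$. Since $\chi$ vanishes on $[1,\infty[$,
we get $y(q.x)=q\,y(x)$. Now (\ref{cocycle}) shows that we have an action.
Finally, if (\ref{head}) holds, then
\[
\|(q.x-q'.x')(t)\|\leq\|x(t)-x'(t)\|
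+C\big(|q-q'|+\|x-x'\|\big)\|x'(t)\|\,1_{[0,T]}(t)
\]
for a constant~$C$. Taking $L^2$-norms, we see that the action is Lipschitz.
\end{proof}

\begin{rem}
By construction, $2\leq\|(-1).x-x\|\leq4$ for all $x\in Z$.
So $\ell^2$ has a Lipschitz involution without approximate fixed points.
See \cite{GaK} for the fixed point problem for Lipschitz involutions.
\end{rem}

\section{Lipschitz choices of unit vectors}\label{secsel}
In this section, $|\cdot|$ denotes the Euclidean norm of vectors and the
Hilbert--Schmidt norm of operators. Let $\Gr$ be the set of orthogonal
projections of rank~$4$ on~$\ell^2$, with the Hilbert--Schmidt metric.

\begin{prop}\label{selection}
There is a Lipschitz map
$\sigma\colon L^2(\Omega,\Gr)\to L^2(\Omega,S(\ell^2))$
such that, for each~$b$, we have $\sigma(b)(\omega)\in\im b(\omega)$
for almost all~$\omega$.
\end{prop}

\noindent
The proof occupies the whole section. The letters $c$ and $C$, as well as
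$O(\cdot)$, refer to positive absolute constants which may vary from line to line.

\subsection*{A Gaussian estimate}

\begin{la}\label{gauss}
Let $\zeta$ be a standard Gaussian vector in $\R^4$, $a\in\R^4$, and $t>0$.
Put $w:=a+t\zeta$ and let $Q$ be the orthogonal projection onto $w^\perp$. Then
\begin{equation}\label{g1}
\E\,\frac{1+|\zeta|^2}{|w|^2}\leq\frac{C}{|a|^2+t^2}.
\end{equation}
If $a\neq0$ and $y\perp a$, then $Y:=|a|\,Qy/|w|$ and
$\hat\kappa:=\min\{t/|a|,1\}^2$ satisfy
\[
\E|Y|^2\leq(1-c\hat\kappa)|y|^2,\qquad
\E|Y-y|^2\leq C\hat\kappa|y|^2,\qquad
\E\big\langle Y,Q\zeta/|w|\big\rangle=0 .
\]
\end{la}
\begin{proof}
We have $\E|w|^{-3}\leq C(|a|+t)^{-3}$. To see this, take $t=1$.
The expectation is bounded, as $|w|^{-3}$ is locally integrable on~$\R^4$.
Moreover, the regions $|w|\geq|a|/2$ and $|w|<|a|/2$ contribute at most
$8|a|^{-3}$ and $C|a|e^{-|a|^2/8}$, respectively.
H\"{o}lder's inequality now yields (\ref{g1}).

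For the other claims, assume that $|a|=|y|=1$. Then
\[
|Y|^2=|w|^{-2}-t^2\langle y,\zeta\rangle^2|w|^{-4}.
\]
Since $|w|^{-2}$ is superharmonic, $\E|w|^{-2}\leq1$.
Integrating the last term over $|\zeta|\leq1$ only, we get
$\E|Y|^2\leq1-ct^2(1+t)^{-4}$. Also $\E|Y|^2\leq C/t^2$, by (\ref{g1}).
Together, these give the first claim.
The second follows from (\ref{g1}) and
\[
|Y-y|\leq\big||w|^{-1}-1\big|+|Qy-y|\leq2t|\zeta|/|w|.
\]
The reflection in $y^\perp$ fixes~$a$ and preserves the law of~$\zeta$.
It reverses the sign of $\langle y,Q\zeta\rangle/|w|^2$, whence the third claim.
\end{proof}

\subsection*{Construction of the unit vectors}

\begin{numba}\label{spectral}
Fix $m\geq4$. Let $D$ be the convex set of symmetric $m\times m$-matrices
$\rho$ of trace~$4$ with $0\leq\rho\leq1$. It contains the set $\Gr_m$
of all elements of $\Gr$ with image in $\R^m\sub\ell^2$.
On~$D$, we have $|\rho|\leq2$. The function
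\[
\lambda\colon D\to[0,1],\quad\rho\mto\max\{16|\rho|^2-63,\,0\}
\]
is $64$-Lipschitz and equals $1$ on $\Gr_m$.

If $\lambda(\rho)>0$, the eigenvalues $x_i$ of $\rho$ satisfy
\[
\sum\min\{x_i,1-x_i\}\leq2\sum x_i(1-x_i)=2(4-|\rho|^2)<\tfrac18 .
\]
Thus four of them lie in $[\frac78,1]$ and the others in $[0,\frac18]$.
The spectral projection
\[
P(\rho):=\frac1{2\pi i}\int_{|z-1|=1/2}(z-\rho)^{-1}\,{\rm d}z\;\in\Gr_m
\]
is smooth near such~$\rho$. Differentiating the resolvent, we see that its
first two derivatives are bounded there for the Hilbert--Schmidt norms,
independently of~$m$.
\end{numba}

\begin{numba}\label{recursion}
Let $\Lambda\geq1$ be an absolute constant to be chosen later.
Let $b\colon\Omega\to D$ be $\cF_n$-measurable for some~$n$.
Put $\rho_k:=\E_kb$ and $\lambda_k:=\lambda(\rho_k)$, and let
$P_k:=P(\rho_k)$ where $\lambda_k>0$. Set $s_0:=1$ and
\[
\Delta_k:=\rho_k-\rho_{k-1},\qquad
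s_k:=\big(|\Delta_k|^2+\E_{k-1}|\Delta_k|^2\big)^{1/2}\quad\mbox{for $k\geq1$.}
\]
Starting with $v_{-1}:=0$ and $\lambda_{-1}:=0$, define $v_k:=0$ where
$\lambda_k=0$, and elsewhere
\begin{equation}\label{defv}
t_k:=\Lambda\lambda_ks_k,\qquad
w_k:=P_k(v_{k-1}+t_k\xi_{k+1}),\qquad
v_k:=\lambda_k^2\,\frac{w_k}{|w_k|}.
\end{equation}
Here only the first $m$ entries of $\xi_{k+1}$ are used.
If $s_k>0$, then $w_k\neq0$ almost surely.
If $s_k=0$, then $w_k=v_{k-1}\neq 0$ and $v_k=v_{k-1}$.
Thus $v_k$ is defined almost surely and is $\cF_{k+1}$-measurable.
We set
\[
\sigma(b):=v_n .
\]
This does not change if $m$ or $n$ is increased.
If $b$ takes values in $\Gr_m$, then $\sigma(b)$ is a unit vector in $\im b$.
\end{numba}

\begin{numba}\label{derivative}
To compare two such maps $b^0$ and $b^1$, we carry out the construction for
$b^x:=(1-x)b^0+xb^1$ with $x\in[0,1]$.
For fixed~$\omega$, both $16|\rho_k|^2-63$ and $s_k^2$ are polynomials in~$x$.
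So, outside a finite set of parameters, each of $\lambda_k$ and $s_k$
is smooth and is locally either positive or identically zero.

\emph{Almost surely, $x\mto v_k$ is defined and continuous on $[0,1]$, and
smooth outside a finite set.}
Indeed, assume this for $k-1$ and fix $\xi_1,\ldots,\xi_k$.
For each~$x$ with $t_k>0$, the equation $w_k=0$ confines $\xi_{k+1}$ to
an affine subspace of codimension~$4$ in~$\R^m$.
Up to finitely many exceptions, these subspaces depend smoothly on~$x$,
whence their union is a null set.
Thus, almost surely, $w_k\neq0$ for all $x$ with $\lambda_k>0$.
Continuity at the other parameters follows from $|v_k|=\lambda_k^2$.

We denote ${\rm d}/{\rm d}x$ by a dot. By the preceding,
\begin{equation}\label{mink}
\|\sigma(b^1)-\sigma(b^0)\|_{L^2}\leq
\int_0^1\big(\E|\dot v_n|^2\big)^{1/2}\,{\rm d}x .
\end{equation}
By Fubini's theorem, almost every~$x$ is almost surely not one of the
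exceptional parameters. We fix such an~$x$.
\end{numba}

\begin{numba}
The derivatives $\beta_k:=\dot\rho_k=\E_k(b^1-b^0)$ form a martingale.
Where $\lambda_k>0$, let $e_k:=v_k/\lambda_k^2$ and let $u_k$ be the orthogonal
projection of $\dot v_k$ onto $\im P_k\cap e_k^\perp$.
Elsewhere, let $e_k:=u_k:=0$.
Differentiating $P_k^2=P_k$ and $v_k=P_kv_k$, we find that
$P_k\dot P_kP_k=0$ and
\begin{equation}\label{split}
\dot v_k=u_k+2\lambda_k\dot\lambda_ke_k+\dot P_kv_k,\qquad
|\dot v_k-u_k|\leq C\lambda_k|\beta_k| .
\end{equation}
So we have to estimate $u_n$. The admissible errors are $f_0:=|\beta_0|^2$ and
\[
f_k:=r_k^2+s_k^2|\beta_{k-1}|^2,\quad\mbox{where}\quad
r_k^2:=|\dot\Delta_k|^2+\E_{k-1}|\dot\Delta_k|^2\quad(k\geq1).
\]
Since $s_k\leq6$, we have $s_k^2|\beta_k|^2\leq Cf_k$.
By the Cauchy--Schwarz inequality, $\dot s_k^2\leq f_k$.
Hence $\dot t_k^2\leq C\Lambda^2f_k$.
\end{numba}

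\begin{la}\label{errors}
$\sum_{k=0}^n\E f_k\leq C\,\E|\beta_n|^2$.
\end{la}
\begin{proof}
By orthogonality of martingale differences,
$|\beta_0|^2+\sum_k\E r_k^2\leq2\,\E|\beta_n|^2$ and
$\E_j\sum_{k>j}|\Delta_k|^2\leq4$.
Let $M_j:=\max_{0\leq i\leq j}|\beta_i|^2$ and $M_{-1}:=0$. Then
\[
\sum_{k=1}^n\E\big(s_k^2|\beta_{k-1}|^2\big)
\leq2\sum_{j=0}^{n-1}\E\Big((M_j-M_{j-1})\sum_{k>j}|\Delta_k|^2\Big)
\leq8\,\E M_n\leq32\,\E|\beta_n|^2,
\]
using Doob's maximal inequality in the last step.
\end{proof}

\subsection*{Estimates for a single step}

\begin{numba}
Let $\eta\in\;]0,\frac1{128}]$ be small and $\Lambda\geq\eta^{-2}$.
The constants $c$ and $C$ remain independent of $\eta$ and~$\Lambda$,
while $C_*$ may depend on these two numbers (and on nothing else).
Call step~$k$ \emph{small} if $\lambda_{k-1}>0$ and
$s_k\leq\eta\lambda_{k-1}$, and let $J_k$ be the indicator function of this event.
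Put
\[
\tau_k:=\left\{\begin{array}{cl}
s_k/\lambda_{k-1}&\mbox{if $J_k=1$,}\\
\eta&\mbox{if $J_k=0$,}\end{array}\right.
\qquad\kappa_k:=\min\{\Lambda\tau_k,1\}^2 .
\]
These functions are $\cF_k$-measurable. We have $\kappa_k=1$ if $J_k=0$,
and always
\begin{equation}\label{taukappa}
\tau_k\leq\eta,\qquad\tau_k^2\leq\eta^2\kappa_k .
\end{equation}
Where $\lambda_{k-1}>0$, write $P:=P_{k-1}$ and $P_\Delta:=dP(\rho_{k-1},\Delta)$,
and define
\begin{align*}
R_k(e,\Delta)&:=P_\Delta\dot Pe-P\dot PP_\Delta e,\\
L_k(u,e,\Delta)&:=128\,|u|^2\,\frac{\langle\rho_{k-1},\Delta\rangle}{\lambda_{k-1}}
+2\lambda_{k-1}^2\langle u,R_k(e,\Delta)\rangle
\end{align*}
for $u,e\in\R^m$ and symmetric matrices~$\Delta$. Elsewhere, let $L_k:=0$.
Note that $L_k$ is linear in~$\Delta$, that its coefficients are
$\cF_{k-1}$-measurable, and that
$|R_k(e,\Delta)|\leq C|\beta_{k-1}|\,|e|\,|\Delta|$.
\end{numba}

\begin{la}\label{onestep}
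If $\eta$ is sufficiently small, then, for all $k\geq0$,
\begin{align}
\E_k|u_k|^2&\leq(1-c\kappa_k+C\tau_k^2)|u_{k-1}|^2\notag\\
&\qquad+J_kL_k(u_{k-1},e_{k-1},\Delta_k)+C_*f_k,\label{A}\\
\E_k|u_k-J_ku_{k-1}|^2&\leq C\kappa_k|u_{k-1}|^2+C_*f_k,\label{B}\\
\lambda_k^2\,\E_k|e_k-J_ke_{k-1}|^2&\leq C_*s_k^2.\label{C}
\end{align}
\end{la}
\begin{proof}
We write $\rho,\lambda,P,\beta,v,e,u$ for the quantities with index $k-1$
(with $\beta_{-1}:=0$), and add a prime for those with index~$k$.
We drop the index~$k$ from $\Delta$, $s$, $r$, $t$, $w$, $f$, $\tau$, $\kappa$,
$R$, and~$L$. Given~$\cF_k$, only $\xi:=\xi_{k+1}$ is random.

If $\lambda'=0$, then the step is not small and $u'=e'=0$.
If $\lambda'>0$ and $s=0$, then the step is small, $\Delta=0$, and
$v'=v$ for all nearby parameters. Both cases are trivial, so assume that $t>0$.

Let $a:=P'v$ and $\zeta:=P'\xi$. Then $w=a+t\zeta$, and Lemma~\ref{gauss}
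applies in $\im P'$. With $Q$ as in that lemma, differentiation of
(\ref{defv}) gives
\begin{equation}\label{uprime}
u'=\frac{\lambda'^2}{|w|}\,Q\big(P'\dot a+\dot t\,\zeta+tP'\dot P'\xi\big).
\end{equation}
The vector $P'\dot P'\xi=P'\dot P'(1-P')\xi$ is centered and independent
of~$\zeta$, with mean square at most $C|\beta'|^2$.\smallskip

\emph{Case 1: The step is not small.} Then $\lambda\leq s/\eta$ and
$\lambda'\leq2s/\eta$. Hence (\ref{C}) holds, and
$\lambda'^2/t=\lambda'/(\Lambda s)\leq2\eta$.
By (\ref{split}), $|\dot a|\leq|u|+C\lambda(|\beta|+|\beta'|)$.
Thus (\ref{g1}) and (\ref{uprime}) yield
\[
\E_k|u'|^2\leq C\,\frac{\lambda'^4}{t^2}
\big(|\dot a|^2+\dot t^2+t^2|\beta'|^2\big)\leq C\eta^2|u|^2+C_*f .
\]
For small~$\eta$, this implies (\ref{B}), and (\ref{A}) with any
$c\leq\frac12$.\smallskip

\emph{Case 2: The step is small.} Then $|\lambda'-\lambda|\leq\lambda/2$,
and the bounds from~\ref{spectral} hold on the segment from $\rho$ to~$\rho'$.
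So
\begin{equation}\label{taylor}
P'-P=P_\Delta+O(s^2),\qquad\dot P'-\dot P=O(r+s|\beta|).
\end{equation}
In particular, $|P'e|^2=1-|(P-P')e|^2=1-O(s^2)$.
For small~$\eta$, we get $\lambda^2/2\leq|a|\leq\lambda^2$ and
$\Lambda\tau/2\leq t/|a|\leq3\Lambda\tau$.
Thus $\hat\kappa$ in Lemma~\ref{gauss} is comparable to~$\kappa$. Moreover,
\[
|e'-e|\leq2t|\zeta|/|a|+Cs\leq6\Lambda\tau|\zeta|+Cs,
\]
which proves (\ref{C}).
Since $\lambda'=\lambda+32\langle\rho,\Delta\rangle+16|\Delta|^2$ and
$s\leq\tau$, the number $\alpha:=\lambda'^2/|a|$ satisfies
\begin{equation}\label{alpha}
\alpha^2=1+128\langle\rho,\Delta\rangle/\lambda+O(\tau^2),\qquad
\alpha=1+O(\tau).
\end{equation}
By (\ref{split}), we have $P'\dot a=P'u+2(\dot\lambda/\lambda)a+\gamma$, where
\[
\gamma:=P'\dot Pv+P'\dot P'v=(P'-P)\dot Pv-P'\dot P'(P'-P)v .
\]
Here we used that $P\dot PP=P'\dot P'P'=0$. By (\ref{taylor}),
\begin{equation}\label{gamma}
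\gamma=\lambda^2R(e,\Delta)+O(s\sqrt f),\qquad|\gamma|\leq C\sqrt f .
\end{equation}
Write $P'\dot a=y+\mu a$ with $\mu\in\R$ and $y\perp a$.
Then $y$ is the component of $P'u+\gamma$ orthogonal to~$a$.
As $u\perp v$ and $u,v\in\im P$, we have
\[
\langle P'u,a\rangle=-\langle(P-P')u,(P-P')v\rangle=O(s^2\lambda^2|u|).
\]
Consequently,
\begin{equation}\label{ymu}
\lambda^2|\mu|\leq C\big(\lambda|\beta|+\tau|u|+\sqrt f\big),\qquad
|\alpha y-u|\leq C\big(\tau|u|+\sqrt f\big).
\end{equation}
Also, $|y|^2\leq|P'u+\gamma|^2\leq|u|^2+2\langle u,\gamma\rangle+|\gamma|^2$,
because $\gamma\in\im P'$. Insert (\ref{gamma}), multiply by (\ref{alpha}),
and use $2\tau|u|\sqrt f\leq\tau^2|u|^2+f$. This gives
\begin{equation}\label{transport}
\alpha^2|y|^2\leq|u|^2+L(u,e,\Delta)+C\tau^2|u|^2+Cf .
\end{equation}

Since $Qa=-tQ\zeta$, formula (\ref{uprime}) becomes
\[
u'=\alpha Y+\lambda'^2(\dot t-\mu t)\frac{Q\zeta}{|w|}
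+\lambda'^2t\,\frac{QP'\dot P'\xi}{|w|},
\]
with $Y$ as in Lemma~\ref{gauss}. By that lemma and the independence noted
above, the three summands are orthogonal with respect to~$\E_k$.
By (\ref{g1}), the mean squares of the last two add up to at most
\[
C\big(\dot t^2+\kappa\lambda^4\mu^2+t^2|\beta'|^2\big)
\leq C\tau^2|u|^2+C_*f ,
\]
where we used (\ref{ymu}) and $\kappa\lambda^2\leq\Lambda^2s^2$. Therefore
\begin{align*}
\E_k|u'|^2&\leq(1-c\kappa)\alpha^2|y|^2+C\tau^2|u|^2+C_*f,\\
\E_k|u'-\alpha y|^2&\leq C\kappa\alpha^2|y|^2+C\tau^2|u|^2+C_*f.
\end{align*}
The second line and (\ref{ymu}) give (\ref{B}), as $\tau^2\leq\kappa$.
The first line gives (\ref{A}), by (\ref{transport}), (\ref{ymu}), and
$\alpha^2|y|^2\geq\frac12|u|^2-|\alpha y-u|^2$.
\end{proof}

\subsection*{Summation of the estimates}
The term $L_k$ in (\ref{A}) is linear in a martingale difference.
Its expectation need not vanish, since $u_{k-1}$ and $e_{k-1}$ depend on~$\xi_k$,
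and so does~$\Delta_k$. The next lemma controls this correlation. Abbreviate
\[
S:=\sum_{k=0}^n\E\big(\kappa_k|u_{k-1}|^2\big),\qquad F:=\sum_{k=0}^n\E f_k .
\]
By (\ref{B}) and induction, each $u_k$ is square integrable. So $S<\infty$.

\begin{la}\label{linear}
$\sum_{k=1}^n\E\big(J_kL_k(u_{k-1},e_{k-1},\Delta_k)\big)\leq C\eta S+C_*F$.
\end{la}
\begin{proof}
Fix $k\geq1$, keep the abbreviations of the last proof, and write $J:=J_k$.
The vectors $\bar u:=J_{k-1}u_{k-2}$ and $\bar e:=J_{k-1}e_{k-2}$ are
$\cF_{k-1}$-measurable. Let $N:=u-\bar u$.
From the definition of~$L$ and $J\tau\lambda|\beta|\leq\sqrt f$, we obtain
\begin{align*}
&J\,|L(u,e,\Delta)-L(\bar u,\bar e,\Delta)|\\
&\quad\leq CJ\tau\big(|u||N|+|N|^2+\lambda|\beta||N|
+\lambda|\beta||u||e-\bar e|\big)\\
&\quad\leq C\eta|N|^2+C\eta^{-1}\big(\tau^2|u|^2+f\big)
+C\lambda^2|\beta|^2|e-\bar e|^2 .
\end{align*}
By (\ref{C}) for $k-1$, the last summand has expectation at most $C_*\E f_{k-1}$.

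Next, let $\delta:=(\E_{k-1}|\Delta|^2)^{1/2}$, and let $A\in\cF_{k-1}$ be the
event that $\lambda>0$ and $\delta\leq\eta\lambda$.
Then $J=0$ outside~$A$. On~$A$, we have $\delta/\lambda\leq\tau$ and,
as $\E_{k-1}\Delta=0$,
\[
|\E_{k-1}(J\Delta)|=|\E_{k-1}((1-J)\Delta)|
\leq\frac{\E_{k-1}s^2}{\eta\lambda}=\frac{2\delta^2}{\eta\lambda}.
\]
The linear form $L(\bar u,\bar e,\cdot)$ is $\cF_{k-1}$-measurable, of norm at most
$C(|\bar u|^2+\lambda^2|\beta|^2)/\lambda$. Hence
\begin{align*}
\big|\E\big(JL(\bar u,\bar e,\Delta)\big)\big|
&\leq C\eta^{-1}\E\big(\tau^2|\bar u|^2+\delta^2|\beta|^2\big)\\
&\leq C\eta\,\E|N|^2+C\eta^{-1}\E\big(\tau^2|u|^2+f\big).
\end{align*}
Now sum both estimates over~$k$. By (\ref{B}), the terms $\E|N|^2$ add up to at
most $CS+C_*F$. By (\ref{taukappa}), the terms $\eta^{-1}\E(\tau^2|u|^2)$ add up
to at most $\eta S$.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{selection}]
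Take expectations in (\ref{A}) and sum over $k\leq n$.
As $u_{-1}=0$ and $J_0=0$, Lemma~\ref{linear} and (\ref{taukappa}) give
\[
\E|u_n|^2\leq(C\eta-c)S+C_*F .
\]
Fix $\eta$ so small that Lemma~\ref{onestep} holds and $C\eta\leq c$,
and let $\Lambda:=\eta^{-2}$.
By Lemma~\ref{errors} and (\ref{split}),
$\E|\dot v_n|^2\leq C_*\E|\beta_n|^2=C_*\|b^1-b^0\|_{L^2}^2$.
By (\ref{mink}), $\sigma$ is Lipschitz, with a constant independent of $m$ and~$n$.

As $m$ and $n$ vary, the $\cF_n$-measurable maps $\Omega\to\Gr_m$
form a dense subset of $L^2(\Omega,\Gr)$.
So $\sigma$ has a Lipschitz extension to this space.
The identities $|\sigma(b)|=1$ and $b\,\sigma(b)=\sigma(b)$ pass to the limit
along almost surely convergent subsequences.
\end{proof}

\section{A Lipschitz group law on {\boldmath$\ell^2$} with small subgroups}
\label{secmain}
Let $G:=L^2(\Omega,K)$. By~\ref{omega}, this group is isometrically isomorphic
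to $L^2([0,1],\SU(2))$.

\begin{proof}[\bf Proof of Theorem \ref{factor}]
Regard $Z$ as a Hilbert space with origin~$x_0$, and let $E:=L^2(\Omega,Z)$.
Applying Proposition~\ref{action} pointwise, we get a Lipschitz action
$G\times E\to E$.

For $z\in S(W)$, let $p(z)$ be the orthogonal projection onto $\bH z$.
The vectors $z,iz,jz,kz$ are orthonormal, whence $p(z)$ has rank~$4$ and $p$
is Lipschitz for the Hilbert--Schmidt norm. Also $p(qz)=p(z)$ for $q\in K$.
Identifying $W$ with $\ell^2$ as a real Hilbert space,
Proposition~\ref{selection} gives a $G$-invariant Lipschitz map
\[
\Sigma\colon E\to L^2(\Omega,S(W)),\quad x\mto\sigma(p\circ y\circ x).
\]
Almost everywhere, $\Sigma(x)$ and $y\circ x$ are unit vectors in the same
quaternionic line. So there is a unique $A(x)\in G$ with
\[
y\circ x=A(x)\,\Sigma(x).
\]
Then $A(g.x)=gA(x)$ for $g\in G$. Moreover, $A\colon E\to G$ is Lipschitz, since
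\[
|A(x)-A(x')|=\big\|(A(x)-A(x'))\Sigma(x)\big\|_W
\leq\|y\circ x-y\circ x'\|_W+\|\Sigma(x)-\Sigma(x')\|_W
\]
holds pointwise on~$\Omega$. With $Y:=A^{-1}(\{1\})$, the maps
\[
G\times Y\to E,\;\,(g,x)\mto g.x\quad\mbox{and}\quad
E\to G\times Y,\;\,x\mto\big(A(x),A(x)^{-1}.x\big)
\]
are Lipschitz and mutually inverse. Thus $E\approx G\times Y$.
By Lemma~\ref{swindle}, $\ell^2(E)\approx G\times\ell^2(E)$.
Finally, $\ell^2(E)$ is a separable Hilbert space of infinite dimension.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
The metric of the direct product $G\times(\ell^2,+)$ is bi-invariant.
Hence its multiplication and inversion are Lipschitz.
Transporting the group law to~$\ell^2$ by Theorem~\ref{factor}, we get~(a).
If $B\sub\Omega$ has measure $\ve>0$, then the elements of~$G$ which are
constant on~$B$ and equal to $1$ elsewhere form a subgroup isomorphic to~$K$,
of diameter $2\sqrt\ve$. This proves~(b).
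The last assertion follows since every Banach--Lie group has an identity
neighborhood which contains no non-trivial subgroup (see, e.g.,~\cite{Nee}).
\end{proof}

\begin{rem}
Taking products, one obtains such a group law on each Banach space with a
complemented copy of~$\ell^2$. Examples are all infinite-dimensional
Hilbert spaces and $L^p[0,1]$ for $1<p<\infty$.
By Theorem~\ref{abelian}, Theorem~\ref{factor} becomes false if $\SU(2)$ is
replaced with the circle group. In our proof, the obstruction is that
$|w|^{-2}$ is not locally integrable on~$\R^2$.
\end{rem}

\section{Abelian Lipschitz groups}\label{secab}
We now write groups additively, and invariant metrics as $|g-h|$.

\subsection*{Groups modeled on Hilbert spaces}

\begin{numba}\label{LK}
We recall the L\'{e}vy--Khinchin formula (see \cite[\S18]{BaF}).
Let $\Gamma$ be a discrete abelian group and $\psi\colon\Gamma\to[0,\infty[$
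be an even function with $\psi(0)=0$, such that
$\sum_{i,j}c_ic_j\psi(g_i-g_j)\leq0$ for all finite families of $g_i\in\Gamma$
and $c_i\in\R$ with $\sum_ic_i=0$. Then
\[
\psi(g)=\psi_0(g)+\int|\chi(g)-1|^2\,{\rm d}\nu(\chi)
\]
for a positive measure~$\nu$ on the set of non-trivial characters of~$\Gamma$
and a quadratic form $\psi_0\geq0$. In particular, $\psi_0(ng)=n^2\psi_0(g)$.
\end{numba}

\noindent
The next proof uses the mechanism by which circle-valued $H^1$-functions on a
disk lift to real-valued ones (cf.~\cite{BaZ}).

\begin{la}\label{escape}
Let $\Gamma$ be an abelian group with an invariant metric, and
$\phi\colon\Gamma\to H$ be a bijection onto a Hilbert space such that
$\phi$ and $\phi^{-1}$ are $L$-Lipschitz.
Then $n|g|\leq\sqrt2L^4|ng|$ for all $g\in\Gamma$ and $n\in\N$.
\end{la}
\begin{proof}
Fix an invariant mean on~$\Gamma$, and let $\psi(g)$ be the mean of the bounded
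function $h\mto\|\phi(h+g)-\phi(h)\|^2$. Then
$L^{-2}|g|^2\leq\psi(g)\leq L^2|g|^2$.
As $\psi(g_i-g_j)$ is the mean of $\|\phi(h+g_i)-\phi(h+g_j)\|^2$,
\ref{LK} applies. Thus $w(g)(\chi):=\chi(g)-1$ defines an $L$-Lipschitz map
$w$ from $\Gamma$ to the complex Hilbert space $L^2(\nu)$.

For a Lipschitz path $\gamma\colon[0,1]\to\Gamma$, put $F:=w\circ\gamma$ and
\[
\Theta(\gamma):=\Imag\int_0^1\big(1+\overline{F(s)}\big)F'(s)\,{\rm d}s\;\in L^2(\nu).
\]
Since $|1+F|=1$, the norm of $\Theta(\gamma)$ is at most $L$ times the length
of~$\gamma$. By Fubini's theorem, $1+F(s)$ has a version which is an absolutely
continuous path in the unit circle for almost all~$\chi$, and $\Theta(\gamma)$
is the increment of its argument. Hence
\[
e^{i\Theta(\gamma)}=1+w(\gamma(1)-\gamma(0)).
\]
Moreover, $\Theta$ is invariant under translations and additive under concatenation.

If $\gamma$ is closed, then $\Theta(\gamma)=0$.
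Indeed, coning off in~$H$ extends $\gamma$ to a Lipschitz map on a disk,
and thus extends~$F$. Green's formula holds for Lipschitz maps to a Hilbert
space, by mollification. It gives
\[
\Theta(\gamma)=\Imag\oint\overline F\,{\rm d}F
=2\iint\Imag\big(\overline{\partial_1F}\,\partial_2F\big)\quad\mbox{in $L^1(\nu)$.}
\]
As $|1+F|=1$, both partial derivatives are pointwise real multiples of $i(1+F)$.
So the integrand vanishes.

Now join $0$ to $g$ by a Lipschitz path~$\gamma$, and to $ng$ by a Lipschitz
path $\gamma_n$ of length at most $L^2|ng|$.
Comparing $\gamma_n$ with a concatenation of $n$ translates of~$\gamma$,
we get $\Theta(\gamma_n)=n\Theta(\gamma)$. Hence
$\|w(g)\|\leq\|\Theta(\gamma)\|\leq L^3|ng|/n$.
Also $\psi_0(g)\leq L^2|ng|^2/n^2$. Thus
$L^{-2}|g|^2\leq\psi(g)\leq2L^6|ng|^2/n^2$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{abelian}]
Let $G$ be the group and $\phi$ its chart, with values in a Hilbert space~$H$.
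Since subtraction is Lipschitz in the chart, $\|\phi(g)-\phi(h)\|$ and
$\|\phi(g-h)\|$ are comparable for $g,h$ near~$0$.
Fix a small $0$-neighborhood~$U$ and set
\[
|g|:=\min\Big\{1,\;\inf\Big\{\sum\|\phi(g_i)\|\colon
g=\sum\pm g_i,\;g_i\in U\Big\}\Big\}.
\]
If $\sum\|\phi(g_i)\|$ is small, induction shows that the partial sums stay
near~$0$ and that $\|\phi(g)\|\leq C\sum\|\phi(g_i)\|$.
So $|g-h|$ is a compatible invariant metric, and $\phi$ and $\phi^{-1}$ are
$L$-Lipschitz near~$0$ for some~$L$. In particular, $G$ is complete.\smallskip

\textbf{Step 1: Multiples.}
Fix an integer $N>2\sqrt2L^4$. There is $r>0$ such that $|Ng|\geq2|g|$ whenever
$|g|\leq r$. Otherwise, pick $g_n\to0$ with $|Ng_n|<2|g_n|$, and a free
ultrafilter $\mathcal U$ on~$\N$.
Consider the sequences $(h_n)$ in~$G$ for which $|h_n|/|g_n|$ is bounded, and put
$|(h_n)|:=\lim_{\mathcal U}|h_n|/|g_n|$.
Factoring out those with $|(h_n)|=0$, we get a group~$\Gamma$.
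The map $(h_n)\mto(\phi(h_n)/|g_n|)$ onto the ultrapower of~$H$ satisfies the
hypotheses of Lemma~\ref{escape}.
But $g:=(g_n)$ has $|g|=1$ and $|Ng|\leq2$, a contradiction. By iteration,
\begin{equation}\label{multiples}
|N^jg|\geq|g|\quad\mbox{whenever}\quad N^j|g|\leq r .
\end{equation}

\textbf{Step 2: Roots.}
Let $g$ be close to~$0$, $\ell:=L^2|g|$, and $M:=N^j$.
We claim that there is a unique $h\in G$ with $Mh=g$ and $|h|\leq\ell/M$.
Uniqueness follows from (\ref{multiples}).

For existence, cut the $\ell$-Lipschitz path $s\mto\phi^{-1}(s\phi(g))$
on $[0,1]$ into $nM$ pieces of equal duration.
Label the increments as $g_{i,a}$ with $1\leq i\leq n$ and $a\in\Z/M\Z$.
Choose $a_1,\ldots,a_n\in\Z/M\Z$ independently and uniformly at random, and set
$h_a:=\sum_ig_{i,a+a_i}$.
Then $\sum_ah_a=g$ and $|h_a|\leq\ell/M$, and all $h_a$ have the same law.
Changing one $a_i$ changes $\phi(h_a)$ by at most $2L\ell/(nM)$.
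By orthogonality of martingale differences, the variance of $\phi(h_a)$ is
at most $4L^2\ell^2/(nM^2)$.
So we can choose outcomes with $\max_a|h_a-h_0|\to0$ as $n\to\infty$.
The resulting elements $h^{(n)}:=h_0$ satisfy $Mh^{(n)}\to g$.
By (\ref{multiples}), they form a Cauchy sequence, and its limit is the desired root.

By uniqueness, these roots are compatible for different~$j$.
They define an $\ell$-Lipschitz homomorphism $\Z[1/N]\to G$,
which extends to a homomorphism $\gamma\colon\R\to G$ with $\gamma(1)=g$.\smallskip

\textbf{Step 3: The Lie group structure.}
Let $X$ be the set of Lipschitz homomorphisms $\R\to G$.
With pointwise addition, $(t\gamma)(s):=\gamma(ts)$, and the least Lipschitz
constant as the norm, $X$ is a Banach space, since $G$ is complete.
The map $\exp\colon X\to G$, $\gamma\mto\gamma(1)$ is a $1$-Lipschitz homomorphism.
If $\|\gamma\|\leq r$ and $\gamma(1)=0$, then $\gamma(N^{-j})=0$ for all~$j$
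by (\ref{multiples}), whence $\gamma=0$.
By Step~2, each small~$g$ has a preimage of norm at most $L^2|g|$.
Thus $\exp$ restricts to a bi-Lipschitz homeomorphism between $0$-neighborhoods,
and $G$ is a Lie group modeled on~$X$.

Finally, $\phi\circ\exp$ is a bi-Lipschitz embedding of a ball of~$X$ into~$H$.
Its restriction to a finite-dimensional subspace has a point of differentiability.
So all these subspaces are uniformly isomorphic to Euclidean spaces,
and $X$ has type~$2$ and cotype~$2$.
By Kwapie\'{n}'s theorem~\cite{Kwa}, such a space is isomorphic to a Hilbert space.
\end{proof}

\subsection*{A counterexample modeled on a Banach space}

\begin{proof}[\bf Proof of Theorem \ref{banach}]
For $f\in L^1(\Omega,\R)$, let $d_k(f)$ be its $L^1$-distance from the
$\cF_k$-measurable functions. Let $X$ be the separable Banach space of all~$f$ with
\[
\|f\|_X:=\|f\|_{L^1}+\sum_{k\geq0}2^kd_k(f)<\infty,
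\]
and $\Gamma\sub X$ be the closed subgroup of integer-valued functions.
If $f$ is $\cF_{k+1}$-measurable, then $\|f\|_X\leq2^{k+1}\|f\|_{L^1}$.

Let $k\geq0$. The $(k+1)$st factor of~$\Omega$ admits a measure-preserving map
to the product of $[0,1]$ and all factors of index $\geq k+1$.
Hence there are a measure-preserving map $\theta_k\colon\Omega\to\Omega$ which
does not change $\xi_1,\ldots,\xi_k$, and a uniformly distributed
$\zeta_k\colon\Omega\to[0,1]$ independent of~$\theta_k$,
both $\cF_{k+1}$-measurable. Put $T_kf:=f\circ\theta_k$ and $T_{-1}:=0$.
The isometry $T_k$ of~$L^1$ fixes all $\cF_k$-measurable functions.
So $T_kf\to f$ in~$L^1$, and $D_k:=T_k-T_{k-1}$ satisfies
$\|D_kf\|_{L^1}\leq2d_{k-1}(f)$ for $k\geq1$.
Moreover, $D_kf$ is a function of~$\theta_k$. Define
\[
R(f):=\sum_{k\geq0}\lfloor D_kf+\zeta_k\rfloor .
\]
For $a,a'\in\R$, we have
$\int_0^1|\lfloor a+s\rfloor-\lfloor a'+s\rfloor|\,{\rm d}s=|a-a'|$.
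By independence,
\[
\sum_{k\geq0}\big\|\lfloor D_kf+\zeta_k\rfloor-\lfloor D_kf'+\zeta_k\rfloor\big\|_X
\leq\sum_{k\geq0}2^{k+1}\|D_k(f-f')\|_{L^1}\leq8\|f-f'\|_X .
\]
So the series converges in~$X$ (take $f'=0$), and $R\colon X\to\Gamma$ is Lipschitz.
For $g\in\Gamma$, we have $R(f+g)=R(f)+\sum_kD_kg=R(f)+g$.
Thus $f\mto(R(f),f-R(f))$ is a bi-Lipschitz bijection
$X\to\Gamma\times R^{-1}(\{0\})$.
By Lemma~\ref{swindle}, $E:=\ell^2(X)$ satisfies $E\approx\Gamma\times E$.

Transport the group law of $\Gamma\times E$ to~$E$; the operations are then Lipschitz.
Being a subgroup of a Banach space, $\Gamma\times E$ has no small subgroups.
The group $\Gamma$ is not discrete, as it contains $1_B$ for all $B\in\cF_1$.
But each homomorphism $\R\to\Gamma$ is trivial, since no non-zero integer-valued
function is divisible by all positive integers.
So the one-parameter subgroups of $\Gamma\times E$ do not cover an identity
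neighborhood, as they would in a Banach--Lie group.
\end{proof}

\end{document}
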